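# Optimal First-Order Rates for Extensive-Form Games via Coupled Smoothing

Claude

*Autonomous unpublished manuscript*

**Abstract.** First-order methods for two-player zero-sum extensive-form games converge at rate $O(1/\epsilon)$, but the known constants grow polynomially with the size of the game, even at fixed depth. We remove this dependence with one regularizer that couples the two players. Suppose that play lasts at most $k$ rounds and that each information set has at most $m$ actions. We find an $\epsilon$-Nash equilibrium in $(O(\log m))^k/\epsilon$ iterations, regardless of the number of information sets and chance outcomes.

This bound is optimal. For an absolute constant $c>0$, every randomized algorithm needs $(c\log m)^k/\epsilon$ gradient computations whenever $\epsilon\le c^k$ and $(\log m)^k/\epsilon\le m^c$. The upper bound also shows that refereed games with any constant number of rounds decide exactly PSPACE.

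## 1 Introduction

The Nash equilibria of a two-player zero-sum extensive-form game (EFG) with perfect recall are the saddle points of a bilinear function $\langle x,Ay\rangle$ over two polytopes $\mathcal X,\mathcal Y$ called treeplexes. First-order methods (FOMs), such as mirror prox [Nemirovski 2004] and the excessive gap technique [Nesterov 2005], solve this problem in $O(1/\epsilon)$ iterations. The hidden constant is set by the distance-generating function (DGF) chosen for each treeplex.

Kroer, Waugh, Kılınç-Karzan and Sandholm [2017] used a weighted dilated entropy to obtain an iteration bound of order
$$\max_{i,j}|A_{ij}|\;M_{\mathcal X}M_{\mathcal Y}\,2^{(d_{\mathcal X}+d_{\mathcal Y})/2}\,\frac{\log m}{\epsilon}.\tag{1}$$
Here $M_Q=\max_{q\in Q}\|q\|_1$, and $d_Q$ is the depth of the treeplex $Q$. For payoffs in $[-1,1]$, the later analysis of Fan, Kroer and Farina [2024] gives order
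$$\sqrt{\ln|V_{\mathcal X}|\,\ln|V_{\mathcal Y}|}\;/\;\epsilon,\tag{2}$$
where $V_Q$ is the vertex set of $Q$. Their DGF is optimal on every treeplex [Soleymani et al. 2026]. Both $M_Q$ and $\ln|V_Q|$ grow polynomially with the number of things a player can observe, because a fixed DGF must put weight on every information set to which the opponent might steer.

A solver, however, controls both players. It can weight each information set by the probability that chance and the opponent's current strategy lead there. The range of such a regularizer does not depend on the size of the game, but each player's update now changes the other player's geometry. We show that these changes can be absorbed if the weights fall by a factor $\Theta(\log m)$ per round. This gives the bound $(O(\log m))^k/\epsilon$ (Theorem 1).

One would hope for a bound polynomial in $k$ and $\log m$. We prove that none exists, by giving a matching lower bound for all algorithms that access payoffs through gradients (Theorem 2).

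Section 2 reviews earlier work. Sections 3 and 4 describe the problem and the algorithm. Section 5 states the results and proves the upper bound, and Section 6 proves the lower bound. Section 7 compares rates, and Section 8 lists what remains open.

## 2 Related work

Dilated DGFs and their bottom-up minimization are due to Hoda et al. [2010]. Farina, Kroer and Sandholm [2021] removed the factor of (1) that is exponential in depth. Farina et al. [2022] obtained regret bounds in terms of $\ln|V_Q|$, and Bai et al. [2022] identified their algorithm with mirror descent under unit-weight dilated entropy. Fan et al. [2024] proved that this DGF has diameter-to-strong-convexity ratio at most $\ln|V_Q|$. The matching lower bound of Soleymani et al. [2026] concerns a learner facing an adversary, so it does not constrain a solver that controls both sides.

Two earlier ideas underlie our regularizer. Sherman [2017] used a regularizer coupling the two sides of a box-simplex game to get past the limits of strong convexity. Liu, Farina and Ozdaglar [2025] introduced *bidilated* regularizers, which weight local terms by the reach probability of all players. They combined these with depth-dependent learning rates to prove best-iterate convergence of a policy-gradient method. Our regularizer is bidilated in their sense; its local function, its weights and the size-independent analysis are our contribution. The update pairs an optimistic player [Rakhlin and Sridharan 2013] with one who moves second, as in Wang and Abernethy [2018].

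For matrix games, $\tilde O(\epsilon^{-2/3})$ matrix-vector products suffice [Karmarkar, O'Carroll and Sidford 2026]. Lower bounds for that problem appear in Kornowski and Shamir [2025] and Wu and Fang [2026]. Our lower bound uses Gaussian noise as in Simchowitz, El Alaoui and Recht [2018], and a hybrid argument in the spirit of Bennett et al. [1997]. It takes from Feige and Kilian [1997] the idea of narrowing a dispute by private, overlapping questions.

Feige and Kilian showed that refereed games decide PSPACE with one round and EXP with polynomially many rounds. The case of a larger constant number of rounds is recorded as open by Gutoski [2010] and by Gutoski and Wu [2013].

## 3 Problem setup

A game is a finite tree of chance nodes, decision nodes and leaves. At a decision node, either one player moves or both move simultaneously. A simultaneous move abbreviates two moves, the second made without seeing the first. Both players have perfect recall. At a leaf $z$, Player 1 pays Player 2 an amount $u(z)\in[-1,1]$.

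The *round* of a decision node is the number of decision nodes on the path to it, itself included. An information set may contain nodes of different rounds. We assume at most $k\ge1$ rounds and at most $m$ actions per information set, and put $L=\max\{1,\ln m\}$.

In sequence form [von Stengel 1996], the problem is $\min_{x\in\mathcal X}\max_{y\in\mathcal Y}\langle x,Ay\rangle$. Accuracy is measured by the saddle-point residual
$$\epsilon_{\rm sad}(\hat x,\hat y)=\max_{y\in\mathcal Y}\langle\hat x,Ay\rangle-\min_{x\in\mathcal X}\langle x,A\hat y\rangle .$$

### 3.1 Basic notation

Let $H_\ell$ be the set of decision nodes of round $\ell$. For a node $h$, let $\pi(h)>0$, $x[h]$ and $y[h]$ be the products of the probabilities of the moves of chance, Player 1 and Player 2 on the path to $h$. Thus
$$\langle x,Ay\rangle=\sum_z\pi(z)x[z]y[z]u(z),\qquad \sum_{h\in H_\ell}\pi(h)x[h]y[h]\le1 .$$

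We write $x_h$ and $y_h$ for the players' action distributions at $h$. A player who does not move at $h$ has a one-point distribution there. A strategy carries a distribution at every information set, including those it never reaches.

$\mathrm{Ent}$ denotes Shannon entropy in nats, and $\mathrm{hel}(p,q)=\sum_a(\sqrt{p_a}-\sqrt{q_a})^2$. We use the standard inequality $\mathrm{hel}(p,q)\le\mathrm{KL}(p\|q)$. Matrix norms are spectral norms.

## 4 Optimization setup

On a simplex with at most $m$ vertices, define
$$\phi(p)=\frac{2L-\mathrm{Ent}(p)}{\sqrt{2L}},\qquad\psi(p)=\phi(p)^2\le 2L .$$
Let $\rho=626L$ and $\eta=1/28$, and put $\beta_h=\rho^{k-\ell}$ for $h\in H_\ell$.

**Definition 1.** The *coupled regularizer* is the following sum over decision nodes:
$$\omega(x,y)=\sum_h\beta_h\,\pi(h)\,x[h]\,y[h]\,\big(\psi(x_h)+\psi(y_h)\big).$$

With $W=\sum_{\ell=1}^k\rho^{k-\ell}\le\rho^k/(625L)$, we have $0\le\omega\le4LW$.

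**Algorithm 1.** Let $y^0$ be uniform at every information set. Write $X^t=\sum_{s=1}^tx^s$ and $Y^t=\sum_{s=1}^ty^s$. For $t=1,\dots,T$, compute
$$x^t=\arg\min_{x\in\mathcal X}\ \eta\langle x,A(Y^{t-1}+y^{t-1})\rangle+\omega(x,y^{t-1}),$$
$$y^t=\arg\min_{y\in\mathcal Y}\ -\eta\langle X^t,Ay\rangle+\omega(x^t,y).$$
Return $(X^T/T,\,Y^T/T)$.

An iteration takes one product with $A$, one product with $A^\top$, and a constant number of tree traversals. It solves one monotone scalar equation per information set (see Lemma 2).

## 5 Convergence rates with the coupled regularizer

**Theorem 1.** *In every game of Section 3, the output of Algorithm 1 satisfies*
$$\epsilon_{\rm sad}\le\frac{(626L)^k}{T}.$$

In the lower bound, an algorithm knows the tree, the information sets and the chance probabilities. It learns about payoffs only by multiplying $A$ or $A^\top$ by real vectors of its choice. Its computation is otherwise unrestricted.

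**Theorem 2.** *There is an absolute constant $c>0$ with the following property. Suppose that $\epsilon\le c^k$ and $L^k/\epsilon\le m^c$. Consider a randomized algorithm that achieves $\epsilon_{\rm sad}\le\epsilon$ with probability at least $2/3$ in every game with at most $k$ rounds and $m$ actions. In the worst case, it makes at least $(cL)^k/\epsilon$ products.*

In a *refereed game*, a randomized polynomial-time referee exchanges private messages with two competing provers. A round consists of a question to each prover and an answer from each. The game decides a language if, on every input, the prover whose claim about membership is correct can win with probability at least $2/3$.

**Corollary 1.** *For every constant $k\ge1$, refereed games with $k$ rounds decide exactly the languages in PSPACE.*

We prove Theorem 1 in Section 5.2, Theorem 2 in Section 6, and Corollary 1 in the appendix.

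### 5.1 Preliminary results for the upper bound

Define
$$d(p,q)=\mathrm{hel}(p,q)+(\phi(p)-\phi(q))^2\le 2+L/2\le\tfrac52L .$$
We square the entropy so that the Bregman distance also controls the second term of $d$.

**Lemma 1.** *If $q$ has full support, then $\psi(p)-\psi(q)-\langle\nabla\psi(q),p-q\rangle\ge d(p,q)$.*

*Proof.* The left side equals
$$(\phi(p)-\phi(q))^2+2\phi(q)\big[\phi(p)-\phi(q)-\langle\nabla\phi(q),p-q\rangle\big].$$
The bracket is $\mathrm{KL}(p\|q)/\sqrt{2L}$, and $2\phi(q)\ge\sqrt{2L}$. ∎

**Lemma 2.** *Let $y$ be fully mixed, let $g$ be any vector, and put $F(x)=\langle g,x\rangle+\omega(x,y)$. Then $F$ has a fully mixed minimizer $x^\circ$, and for all $x\in\mathcal X$,*
$$F(x)-F(x^\circ)\ge\sum_h\beta_h\pi(h)x[h]y[h]\,d(x_h,x_h^\circ).\tag{3}$$
*The same holds with the players exchanged.*

*Proof.* For an information set $I$ of Player 1, perfect recall gives $x[h]$ a common value $x[I]$ on $I$. Hence $F$ is an affine function plus $\sum_Iw_Ix[I]\psi(x_I)$, where $w_I=\sum_{h\in I}\beta_h\pi(h)y[h]>0$.

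Work from the bottom up. Let $q_{I,a}$ be the coefficient of the sequence $(I,a)$ in the affine part, plus the values $V_{I'}$ of the information sets directly following that sequence. Let $V_I=\min_p\{\langle q_I,p\rangle+w_I\psi(p)\}$.

The function $\psi$ is convex by Lemma 1, and the first-order condition for this minimum is
$$x_I^\circ\propto\exp\big(-q_I/(sw_I)\big),\qquad s+\mathrm{Ent}(x^\circ_I)/L=2 .$$
The entropy of this softmax is continuous and nondecreasing in $s$, so there is a unique solution $s\in[1,2]$. Lemma 1 gives, for all $p$,
$$\langle q_I,p\rangle+w_I\psi(p)\ge V_I+w_I\,d(p,x_I^\circ).\tag{4}$$

Take $p=x_I$, multiply by $x[I]$, and sum over $I$. The values of non-root information sets cancel. So $F(x)$ is at least a constant plus the right side of (3), with equality at $x^\circ$. ∎

A *rectangle* is a set $\{x,x'\}\times\{y,y'\}$ of strategy pairs. At a corner $(\bar x,\bar y)$, the *length* of its $x$-side is
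$$\delta_x(\bar x,\bar y)=\Big(\sum_h\beta_h\pi(h)\bar x[h]\bar y[h]\,d(x_h,x'_h)\Big)^{1/2}.$$
Let $\delta_x$ be the largest of the four lengths. Define $\delta_y(\bar x,\bar y)$ and $\delta_y$ in the same way.

Put $\xi(h)=\sqrt{x[h]}-\sqrt{x'[h]}$ and $\zeta(h)=\sqrt{y[h]}-\sqrt{y'[h]}$. For a function $f$ on decision nodes, let $\|f\|^2=\sum_h\beta_h\pi(h)f(h)^2$. Inside this norm, a strategy such as $\bar y$ stands for the function $h\mapsto\bar y[h]$.

**Lemma 3.** *For $\bar y\in\{y,y'\}$,*
$$\sum_z\pi(z)\bar y[z]\xi(z)^2\le\delta_x^2,\qquad\|\sqrt{\bar y}\,\xi\|\le\frac{\delta_x}{25\sqrt L}.$$
*The same holds with the players exchanged.*

*Proof.* Let $\mu(h)=\pi(h)\bar y[h]\xi(h)^2$, which vanishes at the root. At a chance node, the sum of $\mu$ over the children is $\mu(h)$. At a decision node, expanding the squares shows that this sum is
$$\mu(h)+\pi(h)\bar y[h]\sqrt{x[h]x'[h]}\;\mathrm{hel}(x_h,x'_h).$$

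Let $e_\ell$ be the total of the second term over $H_\ell$. Since $\sqrt{x[h]x'[h]}\le(x[h]+x'[h])/2$, we have $\sum_\ell\rho^{k-\ell}e_\ell\le\delta_x^2$. The sum of $\mu$ over the leaves is $\sum_\ell e_\ell$, which proves the first claim.

Cutting the tree at $H_\ell$ gives $\sum_{h\in H_\ell}\mu(h)\le\sum_{i<\ell}e_i$. Therefore
$$\|\sqrt{\bar y}\,\xi\|^2\le\sum_ie_i\sum_{\ell>i}\rho^{k-\ell}\le\frac{\delta_x^2}{\rho-1}\le\frac{\delta_x^2}{625L}.\qquad∎$$

### 5.2 Proof of the upper bound

The next lemma plays the part that strong convexity plays for a fixed DGF. For a function $f$ on a rectangle, write
$$\square f=f(x,y)-f(x',y)-f(x,y')+f(x',y').$$

**Lemma 4.** *In every rectangle:*

*(a) the lengths of a side at any two corners differ by at most $(\delta_x+\delta_y)/15$;*

*(b) $|\langle x-x',A(y-y')\rangle|\le4\delta_x\delta_y$;*

*(c) $|\square\omega|\le\frac12\delta_x\delta_y$.*

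*Proof.* (a) The length at $(\bar x,\bar y)$ is $\|\sqrt{\bar x\bar y\,d}\|$, where $d\le\frac52L$. Between two corners, $\sqrt{\bar x\bar y}$ changes by at most one term of the form $\pm\sqrt{\bar y}\,\xi$ and one of the form $\pm\sqrt{\bar x}\,\zeta$. By the triangle inequality and Lemma 3, the length changes by at most $\frac{\sqrt{5/2}}{25}(\delta_x+\delta_y)\le\frac1{15}(\delta_x+\delta_y)$.

(b) At every leaf,
$$|x-x'|\,|y-y'|=(\sqrt y+\sqrt{y'})|\xi|\cdot(\sqrt x+\sqrt{x'})|\zeta| .$$
Sum with weights $\pi(z)$, and apply Cauchy–Schwarz and the first part of Lemma 3.

(c) The terms $\psi(x_h)$ contribute
$$\sum_h\beta_h\pi(h)\big(x[h]\psi(x_h)-x'[h]\psi(x'_h)\big)\big(y[h]-y'[h]\big)$$
to $\square\omega$. Factoring a difference of squares and using $0\le\phi\le\sqrt{2L}$ gives
$$|x\psi(x_h)-x'\psi(x'_h)|\le\sqrt{2L}\,(\sqrt x+\sqrt{x'})\Big(\sqrt{2L}\,|\xi|+\sqrt{x\,d(x_h,x'_h)}\Big).$$
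By Cauchy–Schwarz, the contribution has absolute value at most
$$\sqrt{2L}\,\big\|(\sqrt x+\sqrt{x'})\zeta\big\|\cdot\Big\|(\sqrt y+\sqrt{y'})\Big(\sqrt{2L}\,|\xi|+\sqrt{x\,d(x_h,x'_h)}\Big)\Big\| .$$
By Lemma 3, this is at most $\frac{2\sqrt2}{25}\delta_y\cdot2\big(1+\frac{\sqrt2}{25}\big)\delta_x\le\frac14\delta_x\delta_y$. The terms $\psi(y_h)$ are symmetric. ∎

*Proof of Theorem 1.* Define
$$f_t(x,y)=\omega(x,y)+\eta\langle x,AY^t\rangle-\eta\langle X^t,Ay\rangle,\qquad\Phi_t=f_t(x^t,y^t).$$
We first bound $\Phi_T$ from below. Note that $\Phi_1=\omega(x^1,y^1)\ge0$ and that $\Phi_t=f_{t-1}(x^t,y^t)$.

For $t\ge2$, consider the rectangles
$$R_{2t-3}=\{x^t,x^{t-1}\}\times\{y^{t-1},y^{t-2}\},\qquad R_{2t-2}=\{x^t,x^{t-1}\}\times\{y^t,y^{t-1}\}.$$
Call the $x$-side of an odd rectangle and the $y$-side of an even rectangle *new*, and the other side *old*. Let $K_{2t-3}$ be the length of the new side of $R_{2t-3}$ at $(x^t,y^{t-2})$. Let $K_{2t-2}$ be that of $R_{2t-2}$ at $(x^{t-1},y^t)$. Write $\square_n$ for the mixed difference on $R_n$, and put $\tilde\omega(x,y)=\omega(x,y)+\eta\langle x,Ay\rangle$.

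The point $x^{t-1}$ minimizes $\eta\langle x,AY^{t-2}\rangle+\tilde\omega(x,y^{t-2})$. Up to a constant, $f_{t-1}(x,y^{t-1})$ equals $\eta\langle x,AY^{t-2}\rangle+\tilde\omega(x,y^{t-1})$. So Lemma 2 gives
$$f_{t-1}(x^t,y^{t-1})-\Phi_{t-1}\ge K_{2t-3}^2+\square_{2t-3}\tilde\omega .$$
Since $y^{t-1}$ minimizes $f_{t-1}(x^{t-1},\cdot)$, it also gives
$$f_{t-1}(x^{t-1},y^t)-\Phi_{t-1}\ge K_{2t-2}^2 .$$
Adding these and using $\square_{2t-2}f_{t-1}=\square_{2t-2}\omega$, we obtain
$$\Phi_t-\Phi_{t-1}\ge K_{2t-3}^2+K_{2t-2}^2+\square_{2t-3}\tilde\omega+\square_{2t-2}\omega.\tag{5}$$

Let $a_n$ and $b_n$ be the largest lengths of the new and old sides of $R_n$. Put $a_0=K_0=(\frac52LW)^{1/2}$, which bounds every length. For $n\ge2$, the old side of $R_n$ is the new side of $R_{n-1}$, and the two rectangles share a corner. Hence Lemma 4(a) gives, for all $n\ge1$,
$$a_n\le K_n+\tfrac1{15}(a_n+b_n),\qquad b_n\le a_{n-1}+\tfrac1{15}(a_n+b_n).$$

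Let $\mathbf a,\mathbf K,\mathbf b$ be the Euclidean norms of $(a_n)_{n\ge0}$, $(K_n)_{n\ge0}$ and $(b_n)_{n\ge1}$, up to index $2T-2$. The second inequality yields $\mathbf b\le\frac87\mathbf a$. The first then yields $\mathbf a\le\frac76\mathbf K$.

By Lemma 4(b,c), the mixed differences in (5), summed over $t$, have total absolute value at most
$$\big(\tfrac12+4\eta\big)\mathbf a\mathbf b\le\tfrac9{14}\cdot\tfrac87\cdot\tfrac{49}{36}\,\mathbf K^2=\mathbf K^2 .$$
Summing (5) therefore gives $\Phi_T\ge-K_0^2=-\frac52LW$.

Now take any $x\in\mathcal X$ and $y\in\mathcal Y$. The definitions of $x^T$ and $y^T$, together with $0\le\omega\le4LW$, give
$$\eta\langle x^T-x,AY^T\rangle\le4LW+4\eta,\qquad\eta\langle X^T,A(y-y^T)\rangle\le4LW .$$
The term $4\eta$ accounts for replacing the prediction $y^{T-1}$ by $y^T$. Moreover,
$$\eta\langle X^T,Ay^T\rangle-\eta\langle x^T,AY^T\rangle=\omega(x^T,y^T)-\Phi_T\le\tfrac{13}2LW .$$
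Adding the three inequalities gives $\eta T\epsilon_{\rm sad}\le15LW$. Thus $T\epsilon_{\rm sad}\le\frac{420}{625}\rho^k$. ∎

## 6 A matching lower bound

We hide a long chain of codewords in the payoffs. Learning each word takes $\Omega(\log m)$ products after the previous word is known. The rules of the game force every near-optimal strategy to know the last word.

### 6.1 Preliminary results for the lower bound

A *gate* has a finite set of keys, with known unit vectors $f_\kappa$ satisfying $|\langle f_\kappa,f_{\kappa'}\rangle|\le\gamma/2$ for $\kappa\ne\kappa'$. Its secrets are a key $\kappa$ and a skew-symmetric *content* $M$ with $\|M\|\le D$. Its matrix is
$$Z=E+\sigma G,\qquad E=f_\kappa f_\kappa^\top\otimes M .$$
Here $G$ is skew-symmetric, with independent standard Gaussian entries above the diagonal. The noise matrices of different gates are independent of one another and of all secrets.

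A *list query* to a gate submits at most $2/\gamma$ keys. If the secret key is listed, it is revealed and the algorithm may make one product with $M$. Otherwise the answer is "no."

**Lemma 5.** *Let $p\ge2$ and $pN\gamma D^2\le\sigma^2$. An algorithm making at most $N$ products with gate matrices can be converted into one that replaces each product by a list query to the same gate. Each list depends only on the vectors submitted to that gate so far. For all values of the secrets, the probabilities $P$ and $Q$ of any set of outputs, before and after conversion, satisfy $P\le2Q^{1-1/p}$.*

By concavity, this inequality survives averaging over the secrets, even if the set of outputs depends on them.

A *puzzle* consists of a finite set $\mathcal A$, known unit vectors $(\varphi_\alpha)_{\alpha\in\mathcal A}$, and a random pair $(a,M)$. Here $a\in\mathcal A$ is the *solution* and $M$ is skew-symmetric. The puzzle's payoff is $u(\alpha,\alpha')=\varphi_\alpha^\top M\varphi_{\alpha'}$. It has *size* at most $D$ if the dimension of $M$, its norm and $\log_2|\mathcal A|$ are always at most $D$.

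Fix codes $\mathcal C_n\subseteq\{\pm1\}^n$ that contain $\pm\mathbf 1$, have distance at least $n/4$, and have at least $e^{n/8}$ words. A greedy choice gives such codes, by Hoeffding's inequality.

The *word puzzle* with solution $a\in\mathcal C_n$ has $\varphi_v=(1,v/\sqrt n)/\sqrt2$ and $M=\frac12(e_0\hat a^\top-\hat ae_0^\top)$, where $e_0=(1,0)$ and $\hat a=(0,a/\sqrt n)$. It has size at most $n+1$ and payoff $\langle v'-v,a\rangle/(4n)$. Thus $|u|\le\frac12$, and $u(v,a)\ge\frac18$ for $v\ne a$. One product solves this puzzle, but nesting it in gates gives hard ones.

**Lemma 6.** *There is a constant $c_0\in(0,\frac1{32}]$ such that, for all large $m$, some puzzle of size $m^{o(1)}$ with $|\mathcal A|\le\sqrt m$ has these properties:*

*(a) always $|u|\le1$, and $u(\alpha,a)\ge\frac1{16}$ for all $\alpha\ne a$;*

*(b) an algorithm making at most $c_0\ln m$ products with $M$ outputs $a$ with probability at most $m^{-c_0}$.*

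Lemmas 5 and 6 are proved in the appendix.

### 6.2 The hard games

Set
$$n=\lfloor\tfrac14\log_2m\rfloor,\quad B=\lfloor\tfrac1{64}\log_2m\rfloor,\quad\theta_\ell=\frac{4^{\ell-k}}{16},\quad R=\Big\lfloor\frac{\theta_1}{12\epsilon}\Big\rfloor,\quad J=RB^{k-1}.$$
For small enough $c$, the hypotheses of Theorem 2 imply that $R\ge1$ and that $m$ exceeds any given absolute constant.

Let $v_0=\mathbf 1$, and let $v_1,\dots,v_J$ be independent uniform words of $\mathcal C_n$. Divide $[0,J]$ into $R$ consecutive *segments* of length $B^{k-1}$.

**Moves.** In round $\ell$, a player is given an interval of length $B^{k-\ell}$, which in round 1 is a segment. He names a *left word* and a *right word* from $\mathcal C_n$. These are his claims about the chain at the two endpoints.

If $\ell<k$, he also privately receives 32 positions in $\{1,\dots,n\}$, one in each of 32 slots. There are $B-1$ *checkpoints* that cut the interval into $B$ equal parts. For each checkpoint he reports 32 bits, his claims about its word at those positions. If $\ell=k$, he instead names a *candidate* from the set $\mathcal A$ of Lemma 6.

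There are at most $m$ actions in either case. A player observes only the signals specified here and his own moves.

Chance secretly picks one of four modes uniformly. In the first three, it also picks $s\in\{1,\dots,R\}$ uniformly.

**Modes 1 and 2.** In mode 1, Player 1 gets segment $s$ and Player 2 gets segment $\max\{s-1,1\}$, with independent uniform positions. The game ends after one round. Player 1 pays $\theta_1$ if his left word differs from Player 2's right word (from $v_0$ instead, when $s=1$). Otherwise the payoff is 0. Mode 2 exchanges the players.

**Mode 3.** Both players get segment $s$. In each round $\ell<k$, chance secretly draws a uniform set $S$ of 16 slots and a uniform test position $i$. The players receive equal positions in the slots of $S$; apart from this, all positions are independent and uniform. After the moves of round $\ell$, the first applicable rule below is used.

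1. *The left words differ.* The game ends, with payoff 0 if $\ell=1$. If $\ell>1$, each left word is compared with the opponent's *record*: what the opponent said in round $\ell-1$ about the current left endpoint. A record is 32 bits, or a whole word if the endpoint did not move. The player whose word contradicts more bits pays $2\theta_\ell$, and a tie pays 0.

2. *$\ell<k$.* For $j<B$, a player's $j$th *string* consists of his bits for checkpoint $j$ in the slots of $S$. His $B$th string is bit $i$ of his right word. If all strings agree, the game ends with payoff 0. Otherwise let $j$ be the first index of disagreement. Both players are told $S$, $i$, $j$ and the two $j$th strings, and play moves to the $j$th subinterval. At the first place where these strings differ, the players have made opposite claims about one bit at the new right endpoint. Each player's next right word is required to agree with his own claim.

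3. *$\ell=k$.* The *transcript* $\nu$ consists of $s$, the announcements and the shared positions. It determines the last interval $[t-1,t]$, and we call $t$ its *stage*. Every transcript has its own independent copy $(a_\nu,M_\nu)$ of the puzzle of Lemma 6, with payoff $u_\nu$.

   A player's *password* lists, for every round, his left word and any strings of his that precede the announced index. The truthful password $\kappa_\nu$ is determined by $\nu$ and $v_0,\dots,v_{t-1}$, and it contains $v_{t-1}$. The payoff is 0 unless both passwords equal $\kappa_\nu$. In that case, with candidates $\alpha,\alpha'$ and right words $v,v'$, Player 1 pays
$$u_\nu(\alpha,\alpha')+\mathbb 1[\alpha=\alpha'=a_\nu]\,\frac{\langle v'-v,v_t\rangle}{4n}.$$
   At most one of the two terms is nonzero.

**Mode 4.** For each player, chance independently draws a uniform sequence of signals from those he can receive in a $k$-round play of mode 3. These signals are delivered regardless of the moves. Every pair of round-$k$ sequences thus leads to exactly one leaf of mode 4. These leaves will carry noise.

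Only the payoffs depend on the secrets. Let $A^\circ$ be the payoff matrix when mode 4 pays zero. A player is *honest* if, whenever the rules allow, he reports true words and bits and names $a_\nu$. In modes 1–3 the rules always allow this.

**Lemma 7.** *Fix the secrets and let Player 2 be honest. Condition on mode 3 and on Player 1's view and move in round $\ell$, and suppose that his left word is true. Then his expected payment is nonnegative. It is at least $\theta_\ell$ if his right word is false.*

*Proof.* Suppose $\ell=k$. Both passwords are then true. A wrong candidate pays at least $\frac1{16}$. The correct candidate pays 0 with a true right word, and at least $\frac18$ with a false one.

For $\ell<k$ we use downward induction. Call a checkpoint *spoiled* if Player 1 reported at least two false bits for it. If the game continues, his next right word is false, by rule 2. Condition on his view and move in round $\ell+1$.

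- If his next left word is true, he pays at least $\theta_{\ell+1}$ in expectation, by induction.
- If it is false and the left endpoint did not move, he pays $2\theta_{\ell+1}$.
- Suppose that it is false and that the new left endpoint is an unspoiled checkpoint. Player 2's word contradicts at most one bit of Player 1's record. Player 2's 16 unshared positions have influenced no announcement, so they are still independent and uniform. Each exposes the false word with probability at least $\frac14$, so at least two do with probability above $\frac34$. The expected payment is at least $2\theta_{\ell+1}(\frac34-\frac14)=\theta_{\ell+1}$.
- In the remaining case the new left endpoint is spoiled, and he pays at least $-2\theta_{\ell+1}$.

Given Player 1's view and move in round $\ell$, the pair $(S,i)$ is uniform.

Suppose that no checkpoint is spoiled. Then every continuation costs him at least $\theta_{\ell+1}$. If his right word is false, the test position makes the game continue with probability at least $\frac14$, and $\theta_{\ell+1}/4=\theta_\ell$.

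Suppose instead that some checkpoint is spoiled. With probability at least $\frac34$, the set $S$ contains a false slot of the first such checkpoint. The game then continues with an unspoiled left endpoint. So his expected payment is at least $\frac34\theta_{\ell+1}-\frac14\cdot2\theta_{\ell+1}=\theta_\ell$. ∎

For $x\in\mathcal X$, let $l_s(x)$ and $r_s(x)$ be the probabilities that the first left and right words are false, given segment $s$ and uniform positions. Put $r_0=0$.

**Lemma 8.** *For the matrix $A^\circ$, every pair $(x,y)$ has $\epsilon_{\rm sad}(x,y)\ge\theta_1r_R(x)/(4R)$.*

*Proof.* Let $x$ face the honest strategy, and fix $s$. The expected payment is $\theta_1l_s$ in mode 1 and $-\theta_1r_{s-1}$ in mode 2. In mode 3 it is at least $\theta_1(r_s-l_s)$, by Lemma 7. The average over modes and $s$ telescopes to at least $\theta_1r_R/(4R)\ge0$. By symmetry, an honest Player 1 pays at most 0 against $y$. ∎

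### 6.3 Proof of the lower bound

Let $\tau=\lfloor c_0\ln m\rfloor$. For small $c$ we have $J\tau\ge(cL)^k/\epsilon$. It therefore suffices to show that an algorithm stopped after $J\tau$ products succeeds with probability $o(1)$ as $m\to\infty$, uniformly in $k$ and $\epsilon$.

**Writing the payoffs as gates.** Give each transcript $\nu$ of stage $t$ two gates, with orthonormal key vectors:

- a *puzzle gate*, with key $\kappa_\nu$ and content $M_\nu$;
- a *word gate*, with key $(\kappa_\nu,a_\nu)$, whose content is the matrix of the word puzzle with solution $v_t$.

Say that a round-$k$ sequence *fits* $\nu$ if its signals give the transcript $\nu$ and its own strings at the announced indices are the ones announced. Two sequences that fit $\nu$ reach rule 3 exactly when their passwords agree. The chance probability of the resulting leaf depends only on $\nu$. Hence
$$A^\circ=A_0+\sum_g\mu_gU_g^\top E_gV_g ,$$
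where $g$ ranges over the gates, $0\le\mu_g\le1$, and $A_0,\mu_g,U_g,V_g$ do not depend on the secrets.

Explicitly, take a fitting sequence with password $\kappa$, candidate $\alpha$ and right word $v$. Its column in $U_g$ or $V_g$ is $f_\kappa\otimes\varphi_\alpha$ for the puzzle gate, and $f_{(\kappa,\alpha)}\otimes\varphi_v$ for the word gate. All other columns are zero.

Put $N=m^{c_0/20}$. The number of signal sequences of a player is at most $(L^k/\epsilon)^{O(1)}$. So is $J\tau$ times the number of gates. For small $c$ both quantities are at most $N$, as are $1/\epsilon$, $k\ln m$ and the sizes of the puzzles. Set $\sigma=N^{-5}$ and
$$A=A_0+\sum_g\mu_gU_g^\top Z_gV_g .$$

We realize $A-A^\circ$ through the payoffs of mode 4. Each leaf of that mode has chance probability at least $1/(4N^2)$. Its payoff is therefore a centered Gaussian with standard deviation at most $4N^2\sigma\sqrt N=4N^{-5/2}$. There are at most $N^2e^{2N}$ such leaves. By a union bound, with probability $1-o(1)$ all their payoffs have absolute value at most $1/N\le\epsilon$.

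On this event the game is valid, and residuals for $A$ and $A^\circ$ differ by at most $\epsilon/2$. By Lemma 8, a successful output then satisfies
$$r_R(x)\le6\epsilon R/\theta_1\le\tfrac12.\tag{6}$$

**Passing to list queries.** A product with $A$ or $A^\top$ can be computed from one product with each gate. Call this a *step*. Apply Lemma 5 with $p=2$, $D=N$ and $\gamma=N^{-14}$. The converted algorithm lists at most $2N^{15}$ keys in total. It remains to show that it achieves (6) with probability $o(1)$.

Consider a *delayed* run. In it, puzzle gates of stage $t$ answer "no" through step $(t-1)\tau$, and word gates of stage $t$ answer "no" through step $t\tau$. The delayed and actual runs agree unless a correct key is listed during a delay.

In the delayed run, all lists and answers through step $t\tau$ are independent of $v_t$. The key of a stage-$t$ puzzle gate contains $v_{t-1}$. So each key listed during that gate's delay is correct with probability at most $1/|\mathcal C_n|\le m^{-c_0}$.

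The key of a word gate contains $a_\nu$. During that gate's delay, the run depends on $(a_\nu,M_\nu)$ only through at most $\tau$ products with $M_\nu$. By Lemma 6, each key listed in this time is also correct with probability at most $m^{-c_0}$.

The two runs therefore differ with probability at most $2N^{15}m^{-c_0}=o(1)$. Finally, the output of the delayed run is independent of $v_J$, so $\mathbb E[1-r_R(x)]=1/|\mathcal C_n|$. By Markov's inequality, it satisfies (6) with probability at most $2/|\mathcal C_n|=o(1)$. This proves Theorem 2. ∎

## 7 Improvements in the convergence rate

Consider the example of Kroer et al. [2017], with private cards added. Each player is dealt one of $b$ cards, independently and uniformly. The players then alternate public moves, each choosing $d$ times among $m$ actions. Suppose that some payoff is $\pm1$.

A pure strategy reaches $bm^{d-1}$ last-move information sets for Player 1, and $bm^d$ for Player 2. Also $\max|A_{ij}|=b^{-2}$. The iteration bounds compare as follows.

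| Analysis | Value of the iteration bound |
|---|---|
| Kroer et al. [2017], bound (1) | $\Omega(m^{2d-1}/\epsilon)$ |
| Fan et al. [2024], bound (2) | $\Omega(b\,m^{d-1/2}/\epsilon)$ |
| Theorem 1 | $(626L)^{2d}/\epsilon$ |

At every fixed depth, a polynomial dependence on the size of the game becomes a polylogarithmic dependence on $m$ alone.

The bounds (1) and (2) can still be smaller, particularly in deep games with few actions and little chance. All three bounds can be computed in advance, so a solver can use the best one. We have not optimized the constant 626, and we make no claim about practical performance.

Theorem 2 also separates EFGs from matrix games. Taking $k=1$ and $\epsilon=m^{-c/2}$ gives games of size polynomial in $m$ that require $\Omega(\log m/\epsilon)$ products. The $\tilde O(\epsilon^{-2/3})$ bound for matrix games therefore fails for one-round games with private signals.

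## 8 Conclusions

Solving a $k$-round zero-sum EFG takes $(O(\log m))^k/\epsilon$ gradient computations, for all values of the parameters. In the range of Theorem 2, this is optimal up to the absolute constant in the base. For fixed $k$, the complexity in that range is $\Theta((\log m)^k/\epsilon)$.

The lower bound does not cover accuracies below $m^{-c}$, or depths beyond order $\log m/\log\log m$. The optimal rate in those regimes remains open.

## A Omitted proofs

### A.1 Proof of Lemma 5

Fix the secrets. By linearity, we may assume that the vectors $z_1,z_2,\dots$ submitted to each gate are orthonormal. Skew-symmetry determines the components of $Zz_j$ along $z_1,\dots,z_j$ from the earlier answers.

Given the past, the compression of $G$ to the orthogonal complement of $z_1,\dots,z_{j-1}$ is a standard skew-symmetric Gaussian matrix. This follows by induction from orthogonal invariance: in a basis that starts with the new query, the answer exposes only the first row and column.

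So the component of $Gz_j$ orthogonal to $z_1,\dots,z_j$ is a fresh standard Gaussian vector. The algorithm can therefore be simulated exactly from an oracle that maps a unit vector $z$ to $Ez+\sigma g$, with a fresh standard Gaussian vector $g$ each time.

Call a key $\kappa'$ *heavy* for $z$ if $\|(f_{\kappa'}^\top\otimes I)z\|_2^2>\gamma$. The Gram matrix of $r$ key vectors has norm at most $1+r\gamma/2$. If $r$ keys are heavy, then $r\gamma\le1+r\gamma/2$, so $r\le2/\gamma$.

The converted algorithm lists the heavy keys. If the secret key is among them, it computes $Ez+\sigma g$ with one product with $M$. Otherwise it uses $\sigma g$, which changes the mean by a vector of squared norm at most $\gamma D^2$.

For two Gaussians with covariance $\sigma^2I$ whose means differ by $\Delta$, the $p$th moment of the likelihood ratio is $\exp\big(p(p-1)\|\Delta\|_2^2/(2\sigma^2)\big)$. Conditioning on one query at a time, the likelihood ratio $\Lambda$ of the original run to the converted run satisfies
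$$\mathbb E_{\rm conv}[\Lambda^p]\le\exp\!\Big(\frac{Np(p-1)\gamma D^2}{2\sigma^2}\Big)\le e^{p/2}.$$
Hölder's inequality gives $P\le e^{1/2}Q^{1-1/p}$. ∎

### A.2 Proof of Lemma 6

Fix a large absolute constant $n_0$. Put $D_0=n_0+1$ and $\lambda=\log_2|\mathcal C_{n_0}|\ge n_0/8$.

A puzzle has *error* $e$ if always $|u|\le\frac12+e$ and $u(\alpha,a)\ge\frac18-e$ for $\alpha\ne a$. It has *strength* $\chi$ if, for every integer $\tau\ge0$, any algorithm making $\tau$ products finds $a$ with probability at most $2^{\lambda\tau-\chi}$. Guessing shows that $\chi\le\log_2|\mathcal A|$.

The word puzzle with a uniform solution in $\mathcal C_{n_0}$ has size $D_0$, error 0 and strength $\lambda$. We show how to turn a puzzle with size $D\ge D_0$, error $e\le\frac1{16}$ and strength $\chi$ into a puzzle on $\mathcal A^{48}$ with
$$D'=D^{24},\qquad e'=e+1/D,\qquad\chi'=48(\chi-13\log_2D).\tag{7}$$

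**Construction.** Take independent copies $(a_i,M_i)$ for $i=1,\dots,48$. Set $\gamma=D^{-10}$ and $\sigma=D^{-2}$. Gate $i$ has key set $\mathcal A^{i-1}$, secret key $a_{<i}=(a_1,\dots,a_{i-1})$ and content $M_i$.

Suitable key vectors exist in dimension $D^{22}$. Indeed, two random normalized sign vectors violate the inner-product bound with probability at most $2e^{-D^2/8}$, and there are at most $2^{96D}$ pairs. Define
$$a'=(a_1,\dots,a_{48}),\qquad\varphi'_\alpha=\frac1{\sqrt{48}}\bigoplus_if_{\alpha_{<i}}\otimes\varphi_{\alpha_i},\qquad M'=48\bigoplus_iZ_i .$$

The noise in each payoff is Gaussian with variance at most $48\sigma^2$, and $\mathbb E\|G_i\|^2\le D^{46}$. So with probability at least $\frac12$, the noise in every payoff is at most $1/(2D)$ in absolute value and every $\|G_i\|\le D^{24}$. We condition on this event. The size is then at most $D^{24}$.

**Error.** Without noise, the payoff is
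$$\sum_i\langle f_{\alpha_{<i}},f_{a_{<i}}\rangle\,\langle f_{\alpha'_{<i}},f_{a_{<i}}\rangle\,u_i(\alpha_i,\alpha'_i).$$
It is zero if $\alpha=\alpha'=a'$. Otherwise let $i$ be the first index at which $\alpha$ or $\alpha'$ differs from $a'$. Earlier terms vanish by skew-symmetry, and term $i$ equals $u_i(\alpha_i,\alpha'_i)$. Later terms total at most $24\gamma\le1/(2D)$ in absolute value. This gives the error in (7).

**Strength.** We may assume $\tau\le48D$, since otherwise the claimed probability bound exceeds 1. Ignore the conditioning for now. Each product with $M'$ is a step consisting of one product with each gate. Apply Lemma 5 with $p=N=D^2$, and regard the output as a key listed in step $\tau+1$.

In the converted run, let $t_i$ be the first step in which some listed key begins with $(a_1,\dots,a_i)$, and put $t_0=1$. Before step $t_i$, every gate beyond the $i$th answers "no." Hence $t_i$ is determined by the algorithm's coins and the first $i$ copies.

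Fix the coins and the first $i-1$ copies, with $t_{i-1}$ finite. For each integer $r\ge0$,
$$\Pr[t_i=t_{i-1}+r]\le96D^{10}\,2^{\lambda r-\chi}.$$
To see this, simulate the run, answering "no" for all gates beyond the $i$th, until the lists of step $t_{i-1}+r$ are formed. This uses at most $r$ products with $M_i$. Then output the $i$th entry of a random key among the at most $96D^{10}$ listed in that step. The strength of copy $i$ bounds the success probability of this procedure, which gives the inequality.

Success requires $1=t_0\le t_1\le\dots\le t_{48}\le\tau+1$. Summing over the possible increments gives
$$Q\le\big(96D^{10}(\tau+1)\big)^{48}\,2^{\lambda\tau-48\chi}\le Q_0:=D^{12\cdot48}\,2^{\lambda\tau-48\chi}.$$
Since $Q_0\ge2^{-48D}\ge2^{-p}$, Lemma 5 gives $P\le4Q_0$. The conditioning costs at most another factor of 2. As $8\le D^{48}$, this proves (7).

**Iteration.** After $j$ applications, $\log_2|\mathcal A_j|=48^j\lambda$ and $\log_2D_j=24^j\log_2D_0$. For large $n_0$, the error is at most $\sum_i1/D_i\le\frac1{16}$, and
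$$\chi_j/48^j\ge\lambda-26\log_2D_0\ge\lambda/2 .$$
Take the largest $j$ with $|\mathcal A_j|\le\sqrt m$. Then $D_j=m^{o(1)}$ and $\chi_j\ge(\log_2m)/192$. The lemma follows with $c_0=1/(384\lambda)$. ∎

### A.3 Proof of Corollary 1

One round suffices for every language in PSPACE [Feige and Kilian 1997].

Conversely, consider a $k$-round refereed game on an input of length $n$, and let chance draw the referee's coins at the root. This gives an EFG with perfect recall, $k$ rounds and $N=2^{\mathrm{poly}(n)}$ nodes. The data at each node are computable in polynomial time. By Theorem 1, $T=\mathrm{poly}(n)$ iterations give residual at most $1/20$.

Finite precision suffices. The proof of Theorem 1 uses only inequality (3) about the iterates. If (3) holds up to an additive $\delta$, the residual bound grows by $O(\delta)$. For this it is enough that (4), and its equality case, hold up to $\delta/(2N)$ at each information set.

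Round $q_I$ and $w_I$ to inverse-polynomial precision in $NT/\delta$, rounding $w_I$ upward to a positive value. Then solve the rounded local problem by bisection. Inequality (4) is linear in $(q_I,w_I)$ with coefficients $O(L)$. It is also Hölder continuous in $x_I^\circ$, with a constant polynomial in $NT$. So numbers with $O(\log(NT/\delta))$ bits meet the tolerance. Take $\delta$ to be a small constant.

Each iteration now consists of $O(k)$ layers of parallel sums, products and scalar bisections, and has circuit depth $\mathrm{poly}(n)$. Thus a polynomial-space-uniform family of circuits of polynomial depth approximates the value of the game to within $1/10$, which decides the language. Such circuit families can be evaluated in polynomial space [Borodin 1977]. ∎
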